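\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Mat}{Mat}
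\newcommand{\AInn}{\overline{\Inn}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}

\title{On the homology of automorphism groups of hyperfinite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the homology of the outer automorphism group of the hyperfinite $\II_1$ factor, regarded as a discrete group: the obstruction class identifies it with the homology of the Eilenberg--Mac Lane space $K(\bT,3)$. We also show that the automorphism group of the hyperfinite $\III_1$ factor is acyclic. Both statements come from a theorem on the approximately inner automorphisms of the injective factors of type $\II_\infty$ and $\III_\lambda$, $0<\lambda\leq 1$. The proof follows a scheme devised by Palmer and Wu for big mapping class groups. It combines a version of Mather's infinite iteration argument for tensor products with a homological stability theorem that holds for every McDuff factor.
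\end{abstract}
\maketitle

\section*{Introduction}

Many large automorphism groups are \emph{acyclic}: as discrete groups, they have the integral homology of a point. Mather \cite{Mat71} proved this for the compactly supported homeomorphisms of $\bR^n$. De la Harpe and McDuff \cite{HM83} brought the subject to operator algebras by proving it for the unitary group of any properly infinite von Neumann algebra.

The latter theorem accounts for the inner automorphisms of an infinite factor. Much less is known about outer automorphisms, even for the hyperfinite $\II_1$ factor $R$. Connes \cite{Con75} proved that $\Out(R)$ is simple, so its first homology vanishes. In degree three there is the \emph{obstruction class} $\Ob\in H^3(\Out(R);\bT)$, where $\bT$ is the circle group; see \cite{Con77,Sut80}. Jones \cite{Jon79} showed that, for a countable group $\Gamma$, every class in $H^3(\Gamma;\bT)$ is the pullback of $\Ob$ along a homomorphism $\Gamma\to\Out(R)$. When $\Gamma$ is amenable, this pullback classifies the injective homomorphisms up to conjugacy, by a theorem of Ocneanu \cite{Ocn85}. For general $\Gamma$ there is no such classification, and one may ask whether homomorphisms to $\Out(R)$ have any further characteristic classes. To our knowledge, no homology group of $\Out(R)$ beyond the first has been determined.

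In this paper we determine all of them, and find that there are no further classes. Throughout, homology and classifying spaces of groups are those of the underlying \emph{discrete} groups. This applies to $\bT$ as well.

\subsection*{Results.}

We regard the obstruction class as a map to an Eilenberg--Mac Lane space.

\begin{athm}\label{thm:A}
The map $\Ob\colon B\Out(R)\to K(\bT,3)$ is an isomorphism on integral homology.
\end{athm}

\begin{rem}
Thus every cohomology class of $\Out(R)$ with constant coefficients is obtained from $\Ob$ by a cohomology operation. In low degrees,
\[
H_3(\Out(R))\cong\bT \qquad\text{and}\qquad H_i(\Out(R))=0 \quad\text{for } i=1,2,4,5 .
\]
In particular, every central extension of $\Out(R)$ splits. The rational homology is the exterior algebra on a copy of $\bT\otimes\bQ$ in degree three, and the homology with finite coefficients is that of $K(\bZ,4)$.
\end{rem}

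For the hyperfinite $\III_1$ factor $R_\infty$ we obtain the homology of the whole automorphism group.

\begin{athm}\label{thm:B}
The group $\Aut(R_\infty)$ is acyclic.
\end{athm}

\subsection*{Results for injective factors.}

Let $\AInn(M)$ be the group of approximately inner automorphisms of a factor $M$, and put $\Out_0(M)=\AInn(M)/\Inn(M)$. The two theorems above are instances of the following one.

\begin{athm}\label{thm:C}
Let $M$ be the injective factor with separable predual of type $\II_\infty$ or of type $\III_\lambda$, $0<\lambda\leq1$. Then $\AInn(M)$ is acyclic, and $\Ob\colon B\Out_0(M)\to K(\bT,3)$ is an isomorphism on integral homology.
\end{athm}

\begin{acor}\label{cor:D}
For $M$ as above, the module homomorphism induces isomorphisms
\[
H_*(\Aut(M))\cong
\begin{cases}
H_*(\bR_{>0}) & \text{in type } \II_\infty,\\
H_*(\bR_{>0}/\lambda^{\bZ}) & \text{in type } \III_\lambda,\ 0<\lambda<1 .
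\end{cases}
\]
\end{acor}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:D}]
By \cite{Con76,KST92}, the module identifies $\Aut(M)/\AInn(M)$ with $\bR_{>0}$ in type $\II_\infty$, with $\bR_{>0}/\lambda^\bZ$ in type $\III_\lambda$ for $\lambda<1$, and with the trivial group in type $\III_1$. So Theorem \ref{thm:C} gives Theorem \ref{thm:B} directly, and it gives Corollary \ref{cor:D} by the Lyndon--Hochschild--Serre spectral sequence. For $M=R\otimes B(\ell^2)$, the group $\AInn(M)$ consists of the trace-preserving automorphisms. Each of these has the form $\alpha\otimes\id$ up to an inner automorphism. Hence $\alpha\mapsto\alpha\otimes\id$ induces an isomorphism $\Out(R)\cong\Out_0(M)$. It respects $\Ob$, and Theorem \ref{thm:A} follows.
\end{proof}

\begin{rem}
As topological groups, $\Aut(R)$ and $\Aut(R_\infty)$ are contractible, by Popa and Takesaki \cite{PT93} and by Ozawa \cite{Oza24} respectively. So $\Aut(R_\infty)$ has the same homology as a discrete group and as a topological group. We do not use these results. We also do not determine the homology of the discrete group $\Aut(R)$, because \cite{HM83} does not apply to the unitary group of $R$, and we do not treat type $\III_0$.
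\end{rem}

\subsection*{Homological stability.}

Half of the proof of Theorem \ref{thm:C} is a stability theorem in which injectivity plays no role.

\begin{athm}\label{thm:E}
Let $\omega$ be a state on a matrix algebra $F$, and let $D$ be the tensor product of countably infinitely many copies of $(F,\omega)$. Let $M$ be a factor with separable predual such that $M\cong M\otimes D$. Then the maps
\[
\Out_0(M)\longrightarrow\Out_0(M\otimes D)\qquad\text{and}\qquad\Out(M)\longrightarrow\Out(M\otimes D)
\]
given by $\alpha\mapsto\alpha\otimes\id$ are isomorphisms on integral homology in all degrees.
\end{athm}

Taking $D=R$, this applies to every McDuff factor.

\subsection*{Strategy.}

The plan is that of Palmer and Wu \cite{PW}, who proved that the mapping class group of a disc minus a Cantor set is acyclic. For a self-similar object, the stabilisation map goes from the automorphism group to a copy of itself. Mather's infinite iteration shows that it kills homology, and a stability theorem shows that it preserves homology. Here the self-similarity is $M\cong M\otimes M$, and each half of the plan needs a new argument.

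The infinite iterate $\alpha\otimes\alpha\otimes\cdots$ of an automorphism is not defined in general, since infinite tensor products depend on a choice of states. We construct a substitute for countable groups that almost preserve a state, and reduce to this case by a simplicial resolution. The construction averages over tensor powers of different lengths. That device is borrowed from the catalysts of quantum information theory \cite{DFLY05,LTW13}.

For stability of a group $G$, we let $G\times G$ act by left and right multiplication on a complex of tuples in $G$ that fix a tensor factor. The complex is contractible by a Baire category argument, modelled on the tensor splitting arguments of McDuff \cite{McD70} and Connes \cite{Con75}. We never need to list its orbits, because self-similarity matches them up before and after stabilisation. An induction then shows that the diagonal $G\to G\times G$ is surjective on the first non-zero relative homology group of the stabilisation map. So there is no such group.

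\subsection*{Outline.}

The tools that we quote are collected in \S\ref{s:bg}. In \S\ref{s:Mather} we carry out the infinite iteration and deduce Theorem \ref{thm:C} from Theorem \ref{thm:E}. In \S\ref{s:hs} we reduce Theorem \ref{thm:E} to the contractibility of a semi-simplicial set, which we prove in \S\ref{s:contr}.

\section{Background}\label{s:bg}

All factors have separable predual, all states are normal and all tensor products are spatial. States need not be faithful. Homology has coefficients in $\bZ$. For an isomorphism $\gamma\colon M\to N$ and $\psi\in M_*$, we write $\gamma\psi=\psi\circ\gamma^{-1}$.

\subsection{Automorphism groups}

For a factor $M$, the unitary group $U(M)$ is a Polish group in the $\sigma$-weak topology, which agrees on $U(M)$ with the $\sigma$-strong$^*$ topology. The group $\Aut(M)$ is Polish in the \emph{$u$-topology} \cite{Haa75}, in which $\beta_n\to\beta$ means that $\|\psi\circ\beta_n-\psi\circ\beta\|\to0$ for all $\psi\in M_*$. The map $\Ad\colon U(M)\to\Aut(M)$ and the action of $\Aut(M)$ on $U(M)$ are continuous. By definition, $\AInn(M)$ is the closure of $\Inn(M)=\Ad U(M)$.

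\begin{lem}\label{lem:perturb}
Let $Q\subseteq M$ be a finite-dimensional subfactor and $W$ a neighbourhood of $1$ in $U(M)$. For every $\beta\in\Aut(M)$ sufficiently close to the identity, there is $w\in W$ such that $\Ad(w)\beta$ fixes $Q$ pointwise.
\end{lem}

\begin{proof}
The unital embeddings $Q\to M$ form a Polish space under pointwise $\sigma$-strong$^*$ convergence, and $U(M)$ acts on it continuously and transitively. By Effros's theorem \cite{Eff65}, the orbit maps of a transitive continuous action of a Polish group on a Polish space are open. So the embeddings $\Ad(w^*)|_Q$ with $w\in W$ form a neighbourhood of the inclusion. Finally, $\beta\mapsto\beta|_Q$ is continuous.
\end{proof}

\subsection{Infinite tensor products}

Given factors $N_k$ with states $\psi_k$, the factor $\bigotimes_k(N_k,\psi_k)$ is generated by the algebras $N_1\otimes\cdots\otimes N_n$ in the GNS representation of the product state. Its tensor factors may be permuted and regrouped; see \cite[Chapter XIV]{Tak03}. We use three standard facts.

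\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} The functionals $\psi\otimes\psi_{n+1}\otimes\psi_{n+2}\otimes\cdots$, for $n\geq1$ and $\psi\in(N_1\otimes\cdots\otimes N_n)_*$, are norm dense in the predual. We call them \emph{finitely supported}.
\item\label{T2} The unitaries of the algebras $N_1\otimes\cdots\otimes N_n$, also called \emph{finitely supported}, are dense in the unitary group. This follows from Kaplansky's density theorem.
\item\label{T3} If $\psi_k'$ are states with $\sum_k\|\psi_k-\psi_k'\|<\infty$, then the states $\psi'_1\otimes\cdots\otimes\psi'_n\otimes\psi_{n+1}\otimes\cdots$ converge in norm. So $\bigotimes_k\psi'_k$ is a normal state on the factor $\bigotimes_k(N_k,\psi_k)$, and its GNS representation identifies this factor with $\bigotimes_k(N_k,\psi'_k)$.
\end{enumerate}

\begin{notation}\label{not:F}
Fix a matrix algebra $F$ with a state $\omega$. For a countable set $A$, put $F_A=\bigotimes_{k\in A}(F,\omega)$. Let $M=L\otimes F_\bN$, where $L$ is a factor. An injection $j\colon\bN\to\bN$ gives a decomposition
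\[
M=(L\otimes F_{j(\bN)})\otimes F_{\bN\smallsetminus j(\bN)}
\]
and an isomorphism of $M$ onto the first tensor factor, which we also call $j$. For $\beta\in\Aut(M)$ we put $\beta^j=j\beta j^{-1}\otimes\id\in\Aut(M)$.
\end{notation}

A permutation of finitely many copies of $F$ is implemented by a unitary in their tensor product.

\begin{lem}\label{lem:shift}
Let $u_n\in F_\bN$ be a unitary implementing a finitely supported permutation of $\bN$ that agrees with $j$ on $\{1,\ldots,n\}$. For all $\beta\in\Aut(M)$ and $v\in U(M)$,
\[
\Ad(u_n^*)\,\beta^j\Ad(u_n)\longrightarrow\beta\qquad\text{and}\qquad u_n^*\,j(v)\,u_n\longrightarrow v .
\]
If $j$ is bijective, then $\Ad(u_n)\to j$.
\end{lem}

\begin{proof}
Let $E\colon M\to M$ apply the product state on $F_{\bN\smallsetminus j(\bN)}$ and then $j^{-1}$. Thus $E\circ j=\id$ and $E\circ\beta^j=\beta\circ E$. If $\psi\in M_*$ is finitely supported, then $\psi\circ\Ad(u_n^*)=\psi\circ E$ for large $n$. By \ref{T1}, $\psi\circ\Ad(u_n^*)\to\psi\circ E$ in norm for every $\psi\in M_*$. This proves the last statement. It also shows that $\psi(u_n^*j(v)u_n)\to\psi(v)$, and that
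\[
\|\psi\circ\Ad(u_n^*)\beta^j\Ad(u_n)-\psi\circ\beta\|=\|\psi\circ\Ad(u_n^*)\circ\beta^j-\psi\circ\beta\circ\Ad(u_n^*)\|
\]
tends to $\|\psi\circ E\circ\beta^j-\psi\circ\beta\circ E\|=0$.
\end{proof}

\subsection{The obstruction class}

Choose a lift $\alpha_g\in\Aut(M)$ of each $g\in\Out(M)$, and unitaries $u_{g,h}$ with $\alpha_g\alpha_h=\Ad(u_{g,h})\alpha_{gh}$. The scalars $\alpha_g(u_{h,k})u_{g,hk}u_{gh,k}^*u_{g,h}^*$ form a $3$-cocycle, whose class is $\Ob$.

The same formula defines $\Ob\in H^3(O;\bT)$ for any crossed module $U\to G$ with cokernel $O$ and kernel $\bT$, where $G$ acts trivially on $\bT$. This class is natural. The crossed module has a classifying space $Y$, with $\pi_1(Y)=O$, $\pi_2(Y)=\bT$ and $k$-invariant $\Ob$, which fits into homotopy fibre sequences
\begin{equation}\label{eq:fibrations}
BU\longrightarrow BG\longrightarrow Y\qquad\text{and}\qquad Y\longrightarrow BO\xrightarrow{\ \Ob\ }K(\bT,3);
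\end{equation}
see \cite{MW50,Lod82}.

\begin{lem}\label{lem:crossed}
Suppose that $U$ is acyclic. Then $G$ is acyclic if and only if $\Ob\colon BO\to K(\bT,3)$ is a homology isomorphism.
\end{lem}

\begin{proof}
The first sequence in \eqref{eq:fibrations} gives $H_*(G)\cong H_*(Y)$. A map to a simply connected space is a homology isomorphism exactly when its homotopy fibre is acyclic. Apply this to the second sequence.
\end{proof}

\begin{thm}[{de la Harpe--McDuff \cite{HM83}}]\label{thm:HM}
The unitary group of a properly infinite von Neumann algebra is acyclic.
\end{thm}

\subsection{Group completion}\label{ss:gc}

Let $\cC$ be a small symmetric monoidal groupoid, and let $|\cC|$ be the realisation of its nerve. Segal \cite{Seg74} constructs a simplicial space whose $k$th term has a natural equivalence to $|\cC|^k$. The construction is functorial for strict symmetric monoidal functors. Its realisation is a connected space, which we denote by $B_\otimes\cC$.

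\begin{thm}[{\cite[\S4]{Seg74}, \cite{MS76}}]\label{thm:gc}
There is a map of $H$-spaces $|\cC|\to\Omega B_\otimes\cC$ that induces an isomorphism $H_*(|\cC|)[\pi_0^{-1}]\cong H_*(\Omega B_\otimes\cC)$, where $\pi_0$ is the monoid of isomorphism classes of $\cC$.
\end{thm}

\section{Mather's infinite iteration argument for tensor products}\label{s:Mather}

In \S\ref{ss:general} we show that it is enough to construct infinite iterates for groups that preserve some auxiliary structure. In \S\ref{ss:application} we construct them when this structure is an almost invariant sequence of states.

\subsection{The general argument}\label{ss:general}

Let $\cC$ be a small symmetric monoidal groupoid, and let $S$ be a lax symmetric monoidal functor from $\cC$ to non-empty sets. Thus there are natural products $S(N)\times S(N')\to S(N\otimes N')$ that are associative, commutative and unital.

\begin{defn}
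For $p\geq0$, let $\cC_p$ be the groupoid of tuples $(N,\xi^0,\ldots,\xi^p)$ with $N\in\cC$ and $\xi^i\in S(N)$. Its morphisms are the morphisms of $\cC$ that respect each $\xi^i$.
\end{defn}

Each $\cC_p$ is symmetric monoidal. Omitting and repeating the $\xi^i$ makes $\cC_\bullet$ a simplicial symmetric monoidal groupoid, with an augmentation to $\cC$.

\begin{prop}[The infinite iteration argument]\label{prop:Mather}
Suppose that, whenever a countable group $\Gamma$ acts on an object $x$ of some $\cC_p$, there are an object $y$ of $\cC_p$ with a $\Gamma$-action and a $\Gamma$-equivariant isomorphism $x\otimes y\cong y$. Then $H_n(|\cC|)[\pi_0^{-1}]=0$ for all $n>0$.
\end{prop}

\begin{proof}
Fix $p$ and put $K=\Omega B_\otimes\cC_p$. An action of a countable group $\Gamma$ on $x$ defines a map $f_x\colon B\Gamma\to|\cC_p|\to K$. The hypothesis gives $[f_x]\cdot[f_y]=[f_y]$ in the group $[B\Gamma,K]$ of free homotopy classes. So $f_x$ is homotopic to the constant map at the unit.

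Taking $\Gamma$ trivial, we see that all of $|\cC_p|$ maps to the unit component of $K$. Hence $\pi_0|\cC_p|$ acts trivially on $H_*(K)$, and Theorem \ref{thm:gc} shows that $H_*(|\cC_p|)\to H_*(K)$ is onto. In particular, $K$ is connected. Every homology class of $|\cC_p|$ is a sum of classes that come from countable groups of automorphisms. Therefore $K$ is acyclic. An acyclic $H$-space is weakly contractible, and so $B_\otimes\cC_p$ is weakly contractible.

Now let $p$ vary, and consider the map from the realisation of $p\mapsto|\cC_p|^k$ to $|\cC|^k$. Over the component of $(N_1,\ldots,N_k)$, it is the Borel construction for the action of $\prod_i\Aut_{\cC}(N_i)$ on the simplicial set $p\mapsto(\prod_iS(N_i))^{p+1}$. This simplicial set is contractible, so the map is a weak equivalence. Realising in $k$ as well, we find that $B_\otimes\cC$ is weakly equivalent to the realisation of $p\mapsto B_\otimes\cC_p$. It is therefore weakly contractible, and Theorem \ref{thm:gc} finishes the proof.
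\end{proof}

\subsection{Application to injective factors}\label{ss:application}

We write $\tau$ for the normalised trace on a finite factor. In this subsection we take
\[
(F,\omega)=(\Mat_2,\tau)\otimes(\Mat_2,\text{a pure state})\otimes(\Mat_d,\omega_0),
\]
and we let $D=F_\bN$, with its product state $\varphi$. The eigenvalues of the density matrix of $\omega_0$ are chosen proportional to $(1)$, to $(1,\lambda)$ with $0<\lambda<1$, or to $(1,2,3)$. Then $D$ is the injective factor of type $\II_\infty$, $\III_\lambda$ or $\III_1$ respectively \cite{AW68,Con76,Haa87}. So it suffices to prove Theorem \ref{thm:C} for $D$.

\begin{defn}
For a state $\psi$, let $[\psi]$ be the norm closure of its orbit under inner automorphisms. A \emph{marked factor} is a pair $(N,[\psi])$ that is isomorphic to $(D,[\varphi])$. The states in $[\psi]$ are called \emph{admissible}, and an isomorphism is \emph{marked} if it preserves admissibility.
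\end{defn}

Note that $[\psi']=[\psi]$ whenever $\psi'\in[\psi]$, since automorphisms act isometrically on the predual.

\begin{lem}\label{lem:marked}
The group of marked automorphisms of a marked factor $N$ is $\AInn(N)$.
\end{lem}

\begin{proof}
We may take $N=D$. Approximately inner automorphisms clearly preserve $[\varphi]$. Conversely, let $\beta$ be marked and let $j(k)=2k$. Separating the odd and even indices gives $D=D\otimes D$ and $\beta^j=\id\otimes\beta$.

Let $\psi_1,\ldots,\psi_m$ be finitely supported functionals, and let $\varepsilon>0$. Moving their supports to odd indices, we find a unitary $u$ such that each $\psi_i\circ\Ad(u)$ has the form $\psi_i'\otimes\varphi$. Choose a unitary $w$ with $\|\varphi\circ\beta\Ad(w)-\varphi\|<\varepsilon$. Then
\[
\|\psi_i\circ\Ad(u)\,\beta^j\Ad(1\otimes w)\Ad(u^*)-\psi_i\|\leq\varepsilon\|\psi_i\|\qquad\text{for all } i .
\]
By \ref{T1}, the identity lies in the closure of the coset $\Inn(D)\beta^j$. Hence $\beta^j\in\AInn(D)$, and Lemma \ref{lem:shift} gives $\beta\in\AInn(D)$.
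\end{proof}

\begin{lem}\label{lem:closure}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{cl:a} Let $(N_k)$ be a non-empty finite or countable family of marked factors, with admissible states $\psi_k$. Then $\bigotimes_k(N_k,\psi_k)$ is marked by $[\bigotimes_k\psi_k]$. This marked factor is unchanged if the $\psi_k$ are replaced by admissible states $\psi_k'$ with $\sum_k\|\psi_k-\psi'_k\|<\infty$.
\item\label{cl:b} Let $(N,[\psi])$ be a marked factor and let $Q$ be $\Mat_{2^k}$ or $R$. Then $Q\otimes N$ is marked by $[\tau\otimes\psi]$. If $e_1,\ldots,e_r\in Q$ are projections with sum $1$ and $\psi_1,\ldots,\psi_r$ are admissible states of $N$, then $\sum_m\tau(e_m\,\cdot\,)\otimes\psi_m$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
Changing finitely many $\psi_k$ to other admissible states does not change $[\bigotimes_k\psi_k]$. By \ref{T3}, neither does a summable change. We may choose marked isomorphisms $N_k\cong D$ under which $\|\psi_k-\varphi\|<2^{-k}$. So the tensor product is isomorphic, with its marking, to a tensor power of $(D,\varphi)$. This tensor power is again $(D,\varphi)$, which proves \ref{cl:a}.

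For \ref{cl:b}, we have $(Q,\tau)\otimes(D,\varphi)\cong(D,\varphi)$, because $(D,\varphi)$ has infinitely many tensor factors $(\Mat_2,\tau)$. Given unitaries $u_m\in N$, put $u=\sum_me_m\otimes u_m$. Then
\[
(\tau\otimes\psi)\circ\Ad(u)=\sum_m\tau(e_m\,\cdot\,)\otimes(\psi\circ\Ad(u_m)),
\]
and we may choose $\psi\circ\Ad(u_m)$ arbitrarily close to $\psi_m$.
\end{proof}

Let $\cC$ be a small model of the groupoid of marked factors and marked isomorphisms, with $\bC$ adjoined as a unit for $\otimes$. For a marked factor $N$, let $S(N)$ be the set of sequences $\xi=(\xi_n)$ of admissible states, where two sequences are identified if their difference tends to zero in norm. Let $S(\bC)$ be a point. The termwise tensor product makes $S$ lax symmetric monoidal. A marked automorphism $\gamma$ fixes $\xi$ exactly when $\|\gamma\xi_n-\xi_n\|\to0$.

\begin{lem}[Infinite iteration lemma]\label{lem:iteration}
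The pair $(\cC,S)$ satisfies the hypothesis of Proposition \ref{prop:Mather}.
\end{lem}

\begin{proof}
Let $\Gamma$ act on $x=(N,\xi^0,\ldots,\xi^p)$. We may assume that $N\neq\bC$. Let $e_{k,m}$, for $m\in\bZ/2^k$, be the diagonal minimal projections of $\Mat_{2^k}$. Put $\tau_{k,m}=\tau(e_{k,m}\,\cdot\,)$, a functional of norm $2^{-k}$. Let $c_k$ be an automorphism of $\Mat_{2^k}$ with $c_k(e_{k,m})=e_{k,m+1}$. Below, $\Gamma$ acts on every copy of $N$, and acts trivially on these matrix algebras.

\smallskip
\emph{Step 1: absorbing the action.} Write $\Gamma$ as an increasing union of finite sets $\Gamma_k$. Among the terms of $\xi^0$, choose states $\psi_k$ such that $\|\gamma\psi_k-\psi_k\|\leq4^{-k}$ for $\gamma\in\Gamma_k$. On the marked factor $B_k=\Mat_{2^k}\otimes N^{\otimes2^k}$, consider the state
\[
\chi_k=\sum_{m=1}^{2^k}\tau_{k,m}\otimes\psi_k^{\otimes m}\otimes\psi_{k+1}^{\otimes(2^k-m)} .
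\]
It is admissible by Lemma \ref{lem:closure}\ref{cl:b}, and $\|\gamma\chi_k-\chi_k\|\leq2^k4^{-k}=2^{-k}$ for $\gamma\in\Gamma_k$. These errors are summable. So, by Lemma \ref{lem:closure}\ref{cl:a}, the group $\Gamma$ acts diagonally by marked automorphisms on
\[
P=\bigotimes_{k\geq1}\,(B_k\otimes N,\ \chi_k\otimes\psi_{k+1}).
\]

Identify both $N\otimes B_k$ and $B_k\otimes N$ with $\Mat_{2^k}\otimes N^{\otimes(2^k+1)}$, keeping the copies of $N$ in order. Then $J_k=c_k\otimes\id$ is an equivariant marked isomorphism $N\otimes B_k\to B_k\otimes N$. Both $J_k(\psi_k\otimes\chi_k)$ and $\chi_k\otimes\psi_{k+1}$ are sums of the terms
\[
\tau_{k,m}\otimes\psi_k^{\otimes m}\otimes\psi_{k+1}^{\otimes(2^k+1-m)} .
\]
The first sum is over $2\leq m\leq2^k+1$ and the second is over $1\leq m\leq2^k$. So they differ by at most $2^{1-k}$ in norm. Using Lemma \ref{lem:closure}\ref{cl:a} again, we obtain an equivariant marked isomorphism
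\[
J=\bigotimes_kJ_k\colon\ N\otimes P=\bigotimes_{k\geq1}\,(N\otimes B_k,\ \psi_k\otimes\chi_k)\longrightarrow P .
\]

The group $\Gamma$ also fixes an element $\eta\in S(P)$. To define $\eta_n$, keep the given state on the blocks $B_k\otimes N$ with $k>n$. On the first $n$ blocks, use the trace on each matrix algebra and $\psi_n$ on each copy of $N$. There are at most $2^{n+2}$ such copies, so for $\gamma\in\Gamma_n$ we have
\[
\|\gamma\eta_n-\eta_n\|\leq2^{n+2}4^{-n}+\sum_{k>n}(2^{-k}+4^{-k-1}).
\]
The right-hand side tends to zero.

\smallskip
\emph{Step 2: absorbing the sequences $\xi^i$.} Define admissible states of $P$ recursively by
\[
\eta^i_{n,0}=\eta_n,\qquad\eta^i_{n,m+1}=J(\xi^i_n\otimes\eta^i_{n,m}).
\]
Since $J$ is equivariant,
\begin{equation}\label{eq:invariance}
\|\gamma\eta^i_{n,m}-\eta^i_{n,m}\|\leq m\,\|\gamma\xi^i_n-\xi^i_n\|+\|\gamma\eta_n-\eta_n\| .
\end{equation}
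As $\Gamma$ is countable, we may choose $k(n)\to\infty$ so slowly that $2^{k(n)}\|\gamma\xi^i_n-\xi^i_n\|\to0$ for all $\gamma$ and $i$. Write $R=\bigotimes_k(\Mat_{2^k},\tau)$ with the trivial $\Gamma$-action, put $c=\bigotimes_kc_k\in\Aut(R)$, and regard $\tau_{k,m}=\tau(e_{k,m}\,\cdot\,)$ as a functional on $R$. The states
\[
\zeta^i_n=\sum_{m=1}^{2^{k(n)}}\tau_{k(n),m}\otimes\eta^i_{n,m}
\]
of $R\otimes P$ are admissible by Lemma \ref{lem:closure}\ref{cl:b}. By \eqref{eq:invariance}, they define $\Gamma$-fixed elements $\zeta^i\in S(R\otimes P)$. Thus $\Gamma$ acts on the object $y=(R\otimes P,\zeta^0,\ldots,\zeta^p)$ of $\cC_p$.

The equivariant marked isomorphism
\[
N\otimes R\otimes P\cong R\otimes N\otimes P\xrightarrow{\ c\otimes J\ }R\otimes P
\]
carries $\xi^i_n\otimes\zeta^i_n$ to the sum that defines $\zeta^i_n$, with the range of $m$ shifted by one. This differs from $\zeta^i_n$ by at most $2^{1-k(n)}$, which tends to zero. So it is an isomorphism $x\otimes y\cong y$.
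\end{proof}

\begin{prop}\label{prop:reduction}
Theorem \ref{thm:E} implies Theorem \ref{thm:C}.
\end{prop}

\begin{proof}
Put $U_k=U(D^{\otimes k})$, $G_k=\AInn(D^{\otimes k})$ and $O_k=\Out_0(D^{\otimes k})$. Let $U_\infty$, $G_\infty$ and $O_\infty$ be their colimits along $u\mapsto u\otimes1$ and $\alpha\mapsto\alpha\otimes\id$.

The only isomorphism classes in $\cC$ are those of $\bC$ and $D$. By Lemma \ref{lem:marked}, it follows that $H_*(|\cC|)[\pi_0^{-1}]\cong H_*(G_\infty)$. So $G_\infty$ is acyclic, by Proposition \ref{prop:Mather} and Lemma \ref{lem:iteration}. The factor $D$ is infinite, so each $U_k$ is acyclic by Theorem \ref{thm:HM}, and hence so is $U_\infty$. Lemma \ref{lem:crossed} now shows that $\Ob\colon BO_\infty\to K(\bT,3)$ is a homology isomorphism.

By Theorem \ref{thm:E}, each map $O_k\to O_{k+1}$ is a homology isomorphism. Hence so is the composite $BO_1\to BO_\infty\to K(\bT,3)$, which is the obstruction map of $O_1$. A second application of Lemma \ref{lem:crossed} shows that $G_1$ is acyclic.
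\end{proof}

\section{Homological stability}\label{s:hs}

We now let $(F,\omega)$ be arbitrary and write $M=L\otimes F_\bN$, as in Notation \ref{not:F}. Every factor in Theorem \ref{thm:E} has this form. The stabilisers that occur in the proof are centralisers in $\Out(M)$, so we first enlarge the class of groups under consideration.

\subsection{Relatively approximately inner automorphisms}

Let $\alpha=(\alpha_i)_{i\in I}$ be a finite family of automorphisms of $M$. Put
\[
\widetilde Z(\alpha)=\{(\beta,v)\in\Aut(M)\times U(M)^I\mid\beta\alpha_i\beta^{-1}=\Ad(v_i)\alpha_i\text{ for all }i\}.
\]
This is a closed subset, and it is a Polish group under the product
\[
(\beta,v)(\beta',v')=(\beta\beta',(\beta(v'_i)v_i)_i).
\]
Its image in $\Out(M)$ is the centraliser $Z(\alpha)$ of the classes $[\alpha_i]$. There is a continuous homomorphism
\[
\iota\colon U(M)\longrightarrow\widetilde Z(\alpha),\qquad\iota(u)=\bigl(\Ad(u),(u\,\alpha_i(u)^*)_i\bigr),
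\]
and a direct calculation gives $(\beta,v)\,\iota(u)\,(\beta,v)^{-1}=\iota(\beta(u))$.

\begin{defn}
Let $\widetilde O(\alpha)$ be the closure of $\iota(U(M))$ in $\widetilde Z(\alpha)$, and let $O(\alpha)$ be its image in $\Out(M)$.
\end{defn}

Thus $O(\alpha)$ is a normal subgroup of $Z(\alpha)$, and for the empty family it is $\Out_0(M)$. It depends only on $M$ and $\alpha$, and not on the tensor decomposition of $M$. If $\gamma$ is a second family, then forgetting the coordinates indexed by $\gamma$ shows that $O(\alpha\cup\gamma)\subseteq O(\alpha)$.

\begin{defn}
An automorphism of $M$ is \emph{trivial on} $A\subseteq\bN$ if it fixes $F_A$ pointwise. Equivalently, it has the form $\alpha'\otimes\id$ with respect to $M=(L\otimes F_{\bN\smallsetminus A})\otimes F_A$. A family is trivial on $A$ if each of its members is.
\end{defn}

Let $\bN'$ be a second copy of $\bN$. Put $M^+=M\otimes F_{\bN'}=L\otimes F_{\bN\sqcup\bN'}$ and $\beta^+=\beta\otimes\id$. The stabilisation map is
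\[
s\colon\Out(M)\longrightarrow\Out(M^+),\qquad[\beta]\longmapsto[\beta^+].
\]
The map $(\beta,v)\mapsto(\beta^+,v\otimes1)$ is continuous and is compatible with $\iota$. So $s$ carries $Z(\alpha)$ into $Z(\alpha^+)$ and $O(\alpha)$ into $O(\alpha^+)$.

For each infinite $A\subseteq\bN$, choose a bijection $\bN\to\bN\sqcup\bN'$ that is the identity outside $A$. It induces an isomorphism $\theta_A\colon M\to M^+$. If $\alpha$ is trivial on $A$, then $\theta_A\alpha_i\theta_A^{-1}=\alpha_i^+$, so conjugation by $\theta_A$ gives isomorphisms $Z(\alpha)\cong Z(\alpha^+)$ and $O(\alpha)\cong O(\alpha^+)$. The next lemma compares these with $s$.

\begin{lem}\label{lem:key}
Let $\alpha$ be trivial on an infinite set $A$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{key:a} The automorphism of $M$ induced by a permutation of $A$ has its class in $O(\alpha)$.
\item\label{key:b} The map $s$ and conjugation by $\theta_A$ induce the same map $Z(\alpha)/O(\alpha)\to Z(\alpha^+)/O(\alpha^+)$.
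\end{enumerate}
\end{lem}

\begin{proof}
Let $j\colon\bN\to\bN$ be an injection that is the identity outside $A$. The unitaries $u_n$ of Lemma \ref{lem:shift} may be chosen in $F_A$, and then $\iota(u_n)=(\Ad(u_n),1)$. If $j$ is bijective, these elements converge to $(j,1)$. This proves \ref{key:a}.

For \ref{key:b}, let $j$ be the restriction to $\bN$ of the inverse of the bijection that defines $\theta_A$. Then $\theta_A^{-1}\beta^+\theta_A=\beta^j$. So we must show that $[\beta]\in O(\alpha)[\beta^j]$ for every $h=(\beta,v)\in\widetilde Z(\alpha)$. Since $\alpha_i^j=\alpha_i$, the pair $h^j=(\beta^j,j(v))$ lies in $\widetilde Z(\alpha)$. By Lemma \ref{lem:shift},
\[
\iota(u_n)^{-1}\,h^j\,\iota(u_n)=\bigl(\Ad(u_n^*)\beta^j\Ad(u_n),\,(u_n^*j(v_i)u_n)_i\bigr)\longrightarrow h .
\]
The left-hand side lies in the closed coset $\widetilde O(\alpha)h^j$, and therefore so does $h$.
\end{proof}

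We shall prove the following statement.

\begin{thm}\label{thm:stab}
If the finite family $\alpha$ is trivial on an infinite set, then $s\colon O(\alpha)\to O(\alpha^+)$ is a homology isomorphism.
\end{thm}

For the empty family this is the first half of Theorem \ref{thm:E}. The second half follows by comparing Lyndon--Hochschild--Serre spectral sequences, since Lemma \ref{lem:key}\ref{key:b} shows that $s$ induces an isomorphism $\Out(M)/\Out_0(M)\cong\Out(M^+)/\Out_0(M^+)$.

\subsection{The complex of split tuples}\label{ss:complex}

If $\alpha$ is trivial on an infinite set $A$, we may absorb $F_{\bN\smallsetminus A}$ into $L$ and renumber the remaining tensor factors. This does not change the map $s\colon O(\alpha)\to O(\alpha^+)$. So we assume from now on that $\alpha$ is trivial on $\bN$, and we put $G=O(\alpha)$ and $G^+=O(\alpha^+)$. The group $G\times G$ acts on $G^{p+1}$ by
\[
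(a,b)\cdot(f_0,\ldots,f_p)=(af_0b^{-1},\ldots,af_pb^{-1}).
\]

\begin{defn}
A tuple in $G^{p+1}$ is \emph{standard} if it has the form $(1,[\gamma_1],\ldots,[\gamma_p])$, where the automorphisms $\gamma_1,\ldots,\gamma_p$ are trivial on a common infinite set. A tuple is \emph{split} if it lies in the $(G\times G)$-orbit of a standard tuple. We write $X_p$ for the set of split tuples in $G^{p+1}$.
\end{defn}

Omitting an entry of a split tuple gives a split tuple. For the first entry of a standard tuple, this is seen by multiplying by $[\gamma_1]^{-1}$. So $X_\bullet$ is a semi-simplicial set with an action of $G\times G$. We have $X_0=G$, which is a single orbit whose stabiliser is the diagonal.

Define $X^+_\bullet$ in the same way, using $G^+$ and the index set $\bN\sqcup\bN'$. The map $s$ induces an equivariant map $X_\bullet\to X^+_\bullet$.

\begin{lem}\label{lem:orbits}
The map $s$ induces a bijection $X_p/(G\times G)\to X_p^+/(G^+\times G^+)$ for every $p$.
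\end{lem}

\begin{proof}
Conjugation by $\theta_\bN$ identifies $G$ with $G^+$ and $X_\bullet$ with $X^+_\bullet$, so it induces a bijection on orbits. We show that $s$ induces the same map. Let $f$ be a standard tuple whose representatives $\gamma_i$ are trivial on the infinite set $A$. Then $s(f)=\theta_Af\theta_A^{-1}$. The automorphism $\theta_A\theta_\bN^{-1}$ of $M^+$ is induced by a permutation of $\bN\sqcup\bN'$, so its class lies in $G^+$ by Lemma \ref{lem:key}\ref{key:a}. Hence $s(f)$ and $\theta_\bN f\theta_\bN^{-1}$ are in the same orbit.
\end{proof}

The stabiliser of a standard tuple $f=(1,[\gamma_1],\ldots,[\gamma_p])$ is the diagonal copy of
\[
G_f=G\cap Z(\alpha\cup\gamma),
\]
and this group contains $O(\alpha\cup\gamma)$ as a normal subgroup.

\begin{lem}\label{lem:stabilisers}
The map $s$ induces an isomorphism $G_f/O(\alpha\cup\gamma)\to G^+_{s(f)}/O(\alpha^+\cup\gamma^+)$.
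\end{lem}

\begin{proof}
Let $A$ be an infinite set on which $\gamma$ is trivial. Conjugation by $\theta_A$ carries $\alpha$ to $\alpha^+$ and $\gamma$ to $\gamma^+$. It therefore carries $G_f$ onto $G^+_{s(f)}$ and $O(\alpha\cup\gamma)$ onto $O(\alpha^+\cup\gamma^+)$. By Lemma \ref{lem:key}\ref{key:b}, applied to the family $\alpha\cup\gamma$, the resulting isomorphism of quotients is the map induced by $s$.
\end{proof}

\subsection{Reduction to contractibility}

For a homomorphism $t\colon H\to H'$, let $H_*(t)$ be the homology of the mapping cone of the induced map of bar complexes. It fits into a long exact sequence
\[
\cdots\longrightarrow H_n(H)\longrightarrow H_n(H')\longrightarrow H_n(t)\longrightarrow H_{n-1}(H)\longrightarrow\cdots,
\]
and it is functorial for commutative squares of groups.

\begin{prop}\label{prop:to-contr}
Suppose that $X_\bullet$ is contractible for every factor $L$ and every finite family $\alpha$ that is trivial on $\bN$. Then Theorem \ref{thm:stab} holds.
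\end{prop}

\begin{proof}
We prove by induction on $n$ that $H_n(s\colon O(\alpha)\to O(\alpha^+))=0$, for all $L$ and $\alpha$ at once. This is clear for $n=0$. Let $n\geq1$, and assume the statement in all degrees $q<n$.

Let $f=(1,[\gamma_1],\ldots,[\gamma_p])$ be a standard tuple, and let $\Delta$ be the common quotient in Lemma \ref{lem:stabilisers}. The relative Lyndon--Hochschild--Serre spectral sequence reads
\[
H_r\bigl(\Delta;\,H_q(O(\alpha\cup\gamma)\to O(\alpha^+\cup\gamma^+))\bigr)\ \Longrightarrow\ H_{r+q}(G_f\to G^+_{s(f)}).
\]
The family $\alpha\cup\gamma$ is trivial on an infinite set, so the inductive hypothesis applies to it. Hence
\begin{equation}\label{eq:stabiliser-vanishing}
H_q(G_f\to G^+_{s(f)})=0\qquad\text{for }q<n .
\end{equation}

Both $X_\bullet$ and $X^+_\bullet$ are contractible, so their Borel constructions are classifying spaces for $G\times G$ and $G^+\times G^+$. Filter the mapping cone of the map between them by skeleta. By Shapiro's lemma and Lemma \ref{lem:orbits}, this gives a spectral sequence
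\[
E^1_{p,q}=\bigoplus_fH_q(G_f\to G^+_{s(f)})\ \Longrightarrow\ H_{p+q}(s\times s),
\]
where $f$ runs over standard representatives of the orbits in $X_p$. By \eqref{eq:stabiliser-vanishing}, the rows $q<n$ vanish. So the edge map
\[
H_n(s)=E^1_{0,n}\longrightarrow H_n(s\times s)
\]
is surjective. It is induced by the diagonal homomorphisms of $G$ and $G^+$.

The two projections induce a map $H_n(s\times s)\to H_n(s)\oplus H_n(s)$. This is also surjective, since the inclusions of the two factors give a right inverse. The composite of these two surjections is the diagonal map
\[
H_n(s)\longrightarrow H_n(s)\oplus H_n(s),\qquad z\longmapsto(z,z).
\]
The diagonal of an abelian group is surjective only if the group is zero. So $H_n(s)=0$.
\end{proof}

\section{Proof of contractibility}\label{s:contr}

We keep the notation of \S\ref{ss:complex}. The simplices of a finite subcomplex of $X_\bullet$ may be split with respect to unrelated tensor decompositions. We find a common cone point for them by showing that a generic element of $\widetilde O(\alpha)$ works for each one.

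Recall the Banach--Mazur game on a Polish space: two players alternately choose non-empty open sets $W_1\supseteq V_1\supseteq W_2\supseteq V_2\supseteq\cdots$. If the second player, who chooses the $V_n$, has a strategy that forces $\bigcap_nV_n$ to lie in a given subset, then that subset is comeagre \cite[Theorem 8.33]{Kec95}.

\begin{lem}\label{lem:generic}
Let $A\subseteq\bN$ be infinite. Let $T_A$ be the set of those $(\beta,v)\in\widetilde O(\alpha)$ for which there is a unitary $w$ such that $\Ad(w)\beta$ is trivial on an infinite subset of $A$. Then $T_A$ is comeagre in $\widetilde O(\alpha)$.
\end{lem}

\begin{proof}
Fix a compatible metric on $\widetilde O(\alpha)$ and a compatible complete metric $d$ on $U(M)$. We describe a strategy for the second player. Along with $V_n$, this player chooses an index $k_n\in A$, larger than the previous ones, and unitaries $u_n,w_n$. Writing $Q_n=F_{\{k_1,\ldots,k_n\}}$, we require:
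\begin{enumerate}[label=(\roman*)]
\item\label{g:1} $\iota(u_n)\in V_n$, and $V_n$ has diameter less than $2^{-n}$;
\item\label{g:2} $w_nu_n$ commutes with $Q_n$, and $d(w_n,w_{n-1})<2^{-n}$;
\item\label{g:3} for every $(\beta,v)\in V_n$ there is a unitary $w$ with $d(w,w_n)<2^{-n-1}$ such that $\Ad(w)\beta$ fixes $Q_n$ pointwise.
\end{enumerate}
We start from $w_0=1$, $Q_0=\bC$ and $V_0=\widetilde O(\alpha)$, for which \ref{g:3} holds.

Suppose that the first player has chosen $W_n\subseteq V_{n-1}$. As $\iota(U(M))$ is dense, there is a unitary $u$ with $\iota(u)\in W_n$. By \ref{g:3} for $n-1$, there is a unitary $w_n$ with $d(w_n,w_{n-1})<2^{-n}$ such that $w_nu$ lies in
\[
Q_{n-1}'\cap M=L\otimes F_{\bN\smallsetminus\{k_1,\ldots,k_{n-1}\}}.
\]
By \ref{T2}, we can approximate $w_nu$ by a finitely supported unitary $z$ of this algebra. Put $u_n=w_n^*z$. Since $\iota$ is continuous, $\iota(u_n)\in W_n$ if the approximation is close enough. Choose $k_n\in A$ beyond the previous indices and beyond the support of $z$. Then \ref{g:2} holds.

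Let $V_n\subseteq W_n$ be a small open neighbourhood of $\iota(u_n)$, so that \ref{g:1} holds. For $(\beta,v)\in V_n$, the automorphism $\Ad(w_n)\,\beta\Ad(z^*)$ is close to the identity, and it agrees with $\Ad(w_n)\beta$ on $Q_n$. By Lemma \ref{lem:perturb}, there is a unitary $w'$ close to $1$ such that $\Ad(w'w_n)\beta$ fixes $Q_n$ pointwise. So \ref{g:3} holds once $V_n$ is small enough. This completes the description of the strategy.

Now let $(\beta,v)\in\bigcap_nV_n$. By \ref{g:1} we have $\Ad(u_n)\to\beta$, and by \ref{g:2} the $w_n$ converge to a unitary $w$. Hence $\Ad(w_nu_n)\to\Ad(w)\beta$. For $n\geq m$, the automorphism $\Ad(w_nu_n)$ fixes $Q_m$ pointwise, and therefore so does the limit. Thus $\Ad(w)\beta$ is trivial on $\{k_1,k_2,\ldots\}$, and $(\beta,v)\in T_A$.
\end{proof}

\begin{thm}\label{thm:contr}
The semi-simplicial set $X_\bullet$ is contractible.
\end{thm}

\begin{proof}
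Write $[g]\in G$ for the image of $g\in\widetilde O(\alpha)$. Let $f$ be a $p$-simplex, say
\[
f=([a],[b])\cdot(1,[\gamma_1],\ldots,[\gamma_p]),
\]
where $a,b\in\widetilde O(\alpha)$ and the $\gamma_i$ are trivial on an infinite set $A$. If $g\in T_A$, then $(1,[\gamma_1],\ldots,[\gamma_p],[g])$ is standard. So $(f,[g])$ is a $(p+1)$-simplex for every $g\in aT_Ab^{-1}$. By Lemma \ref{lem:generic}, this is a comeagre subset of the Polish group $\widetilde O(\alpha)$.

Given a finite subcomplex of $X_\bullet$, the Baire category theorem therefore provides a single $g$ such that $(f,[g])$ is a simplex for all its simplices $f$. So the inclusion of the subcomplex extends over its cone. Every map from a sphere to $|X_\bullet|$ lands in a finite subcomplex and is thus null-homotopic. As $|X_\bullet|$ is a non-empty CW complex, it is contractible.
\end{proof}

By Proposition \ref{prop:to-contr}, this proves Theorem \ref{thm:stab} and hence Theorem \ref{thm:E}. Theorem \ref{thm:C} then follows from Proposition \ref{prop:reduction}.

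\end{document}
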